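\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\e}{\varepsilon}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mT}{\mathcal{T}}
\newcommand{\pf}[1]{\medskip\noindent\textbf{Proof of #1.}}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}

\begin{document}

\title{Rayleigh's Conjecture for Polyharmonic Operators of Large Order}
\author{Claude}
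\date{Autonomous unpublished manuscript}

\begin{abstract}
We study which open sets $\Om\subseteq\R^n$ of given measure minimise the clamped Rayleigh quotients
\[
\La^m_q(\Om):=\inf_{u\in C^\infty_c(\Om)\setminus\{0\}}\frac{\|\D^m u\|_{L^2(\Om)}}{\|u\|_{L^q(\Om)}},\qquad q\in\{2,\infty\}.
\]
For $q=\infty$ we show that the ball is optimal for every order $m>n/2$. Building on this, we prove the polyharmonic form of Rayleigh's conjecture in every dimension, the plane included, for all but finitely many orders: if $m\geq m_0(n)$, the ball is the unique minimiser of the first Dirichlet eigenvalue of $(-\Delta)^m$. The inequality comes with a remainder which is quadratic in the Fraenkel asymmetry, and this exponent is optimal. No regularity of $\Om$ and no information on the sign of the eigenfunction are needed. Symmetrisation is replaced by restriction to the lines through a maximum point.
\end{abstract}

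\maketitle

\section{Introduction}

Let $n\geq2$ and $m\geq1$ be integers, and let $\Om\subseteq\R^n$ be a non-empty open set of finite measure $|\Om|$. This paper concerns the influence of the shape of $\Om$ on the quantities
\begin{equation}\label{1.1}
\La^m_q(\Om):=\inf_{u\in C^\infty_c(\Om)\setminus\{0\}}\frac{\|\D^m u\|_{L^2}}{\|u\|_{L^q}},\qquad \|\D^m u\|_{L^2}^2=\int_{\R^n}u\,(-\Delta)^mu,
\end{equation}
for $q=2$ and $q=\infty$. The square of $\La_2^m(\Om)$ is the first eigenvalue of the clamped problem
\[
\left\{\begin{array}{ll}
(-\Delta)^mu=(\La_2^m)^2\,u&\text{in }\Om,\\
u=|\D u|=\dots=|\D^{m-1}u|=0&\text{on }\partial\Om.
\end{array}\right.
\]
When $2m>n$, the number $\La^m_\infty(\Om)^{-2}$ is the supremum of the Green function on the diagonal, that is, the largest deflection produced by a unit point load. By \emph{Rayleigh's conjecture of order $m$} we mean the assertion that $\La^m_2(\Om)\geq\La^m_2(\B)$, where $\B$ is a ball with $|\B|=|\Om|$.

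For $m=1$ this is the Faber-Krahn inequality, whose sharp quantitative form is due to Brasco, De Philippis and Velichkov \cite{BDV}. For $m=2$ it is the original conjecture on the clamped plate. Following work of Talenti \cite{T}, it was proved by Nadirashvili \cite{N} for $n=2$ and by Ashbaugh and Benguria \cite{AB} for $n=2,3$. The dimensions $n=4,5$ are treated in the recent preprints \cite{S,DSZ}, and nonlinear variants in \cite{BL,L}.

Much less is available for $m\geq3$. Balls are critical shapes \cite{BuL}, and there are estimates and asymptotics for the eigenvalues as $m$ grows \cite{BF}. However, we know of no published proof of the conjecture for any $m\geq3$ in any dimension $n\geq2$. There are two obstacles. Eigenfunctions need not have one sign (see \cite{GGS}). Moreover, for $m\geq3$ the function $\Delta u$ is not radially monotone even on the ball, so rearranging it cannot give a sharp bound.

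Our starting point is the paper of Katzourakis and Parini \cite{KP} on the $\infty$-Bilaplacian. They proved that balls minimise the clamped quotient $\|\Delta u\|_{L^\infty}/\|u\|_{L^\infty}$ in every dimension. Their argument takes place at a single maximum point of $|u|$, and this makes the sign of $u$ elsewhere irrelevant. We carry this principle over to all orders and then use it on the linear eigenvalue problem.

\smallskip
\noindent\textbf{Notational convention:} \emph{$\B_r(x)$ is the open ball of centre $x$ and radius $r$, $\B_r=\B_r(0)$, $\om_n=|\B_1|$, and $\fint$ is the average over $\theta\in\mathbb S^{n-1}$. The Fraenkel asymmetry $\mA(\Om)$ is the minimum of $|\B\setminus\Om|/|\B|$ over all balls $\B$ with $|\B|=|\Om|$. It vanishes exactly when $\Om$ is a ball up to a null set.}
\smallskip

The first theorem deals with the $L^\infty$ quotient, for all orders at which it is positive.

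\begin{theorem}[Faber-Krahn inequality for the $L^\infty$ quotient]\label{theorem1}
Let $2m>n\geq2$, let $\Om\subseteq\R^n$ be open with $|\Om|=|\B_R|$, and set
\begin{equation}\label{kappa}
\kappa:=n\om_n4^{m-1}(2m-n)\big((m-1)!\big)^2.
\end{equation}
Then
\[
\La^m_\infty(\Om)^2\geq\La^m_\infty(\B_R)^2=\kappa R^{n-2m},
\]
and the inequality is strict unless $\mA(\Om)=0$.
\end{theorem}

For $m=2$ this is within reach of symmetrisation, in the manner of \cite{KP}; the orders $m\geq3$ are the new ones. The second theorem is the principal result of the paper.

\begin{theorem}[Rayleigh's conjecture for large orders, with sharp stability]\label{theorem2}
For every $n\geq2$ there exist $m_0\in\mathbb N$ and $c>0$, depending only on $n$, with the following property. If $m\geq m_0$, $\Om\subseteq\R^n$ is a non-empty open set of finite measure and $\B$ is a ball with $|\B|=|\Om|$, then
\begin{equation}\label{main}
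\La^m_2(\Om)\geq\big(1+c\,\mA(\Om)^2\big)\La^m_2(\B).
\end{equation}
In particular, up to null sets, balls are the only minimisers of the first Dirichlet eigenvalue of $(-\Delta)^m$ under a volume constraint.
\end{theorem}

We stress that $m_0$ does not depend on $\Om$, and that \eqref{main} is an exact inequality for each $m\geq m_0$. The exponent $2$ cannot be lowered (Remark \ref{sharp}). We do not compute $m_0(n)$, and we do not settle the conjecture for the finitely many orders below it.

We end by describing the method and its relation to known ideas. The energy $\|\D^mu\|^2_{L^2}$ dominates the average of a one-dimensional energy over the lines through any given point, with equality for radial functions (Lemma \ref{lines}). This expresses a monotonicity in the angular momentum, of the kind familiar from sharp Rellich inequalities \cite{Y}. On each line only the two nearest boundary points are retained, as in the mean distance inequalities of Davies \cite{Da} and Owen \cite{O}. The projective symmetry of $d^{2m}/dt^{2m}$ then gives explicit bounds; the constants for an interval which enter here are known, see \cite{Ka}. This proves Theorem \ref{theorem1} when $m\geq n$.

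For large $m$, the same bounds force every competitor of the ball to concentrate at the scale $m^{-1/2}$ about its maximum point. The $L^2$ norm then acts almost as a point evaluation, a phenomenon observed on an interval by B\"ottcher and Widom \cite{BW}. The main difficulty is to make this exact. We show that on every line the error is a small multiple of the deficit in the $L^\infty$ problem, however small that deficit is (Proposition \ref{oneline}).

\section{Restriction to lines and the Faber-Krahn inequality for the $L^\infty$ quotient}

This section contains the proof of Theorem \ref{theorem1}, together with two lemmas which are needed again later. We assume $2m>n$ and put
\[
\al:=m-\frac n2,\qquad d\nu(\tau):=\al\tau^{\al-1}d\tau\ \text{ on }(0,\infty),
\]
so that $\nu((0,r^2))=r^{2\al}$. The symbols $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(\nu;\R^2)$.

Every $w\in C_c^\infty(\R)$ can be written as $w(t)=W_0(t^2)+tW_1(t^2)$ with $W_0,W_1$ smooth on $[0,\infty)$ (Section \ref{useful}). We define its \emph{density} $f=(f_0,f_1)$ and its energy by
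\[
f_i(\tau):=\frac{(-1)^m}{\al\,(m-1)!}\,\tau^{\frac{n+i}2}W_i^{(m)}(\tau),\qquad Q(w):=\|f\|^2 .
\]
Taylor's formula for $W_0$ and $W_1$ reads
\begin{equation}\label{rep}
w(t)=\int_{t^2}^\infty\pi_\tau(t)\,d\nu(\tau),\qquad \pi_\tau(t):=\Big(1-\frac{t^2}\tau\Big)^{m-1}\Big(f_0(\tau)+\frac{t}{\sqrt\tau}f_1(\tau)\Big).
\end{equation}
Conversely, by \eqref{rep} each $f\in C_c^\infty((0,r^2);\R^2)$ is the density of some $w\in C^\infty_c(-r,r)$.

These definitions and \eqref{kappa} also make sense for $n=1$. We denote the resulting objects by $\tilde f,\tilde\nu,\tilde\kappa$, and note that
\begin{equation}\label{weights}
f\,d\nu=\tilde f\,d\tilde\nu,\qquad d\nu=\gamma\,\tau^{\frac{1-n}2}d\tilde\nu,\qquad\gamma:=\frac{2m-n}{2m-1}\leq1 .
\end{equation}

\begin{lemma}\label{lines}
Let $n\geq1$, $u\in C_c^\infty(\R^n)$ and $w_\theta(t):=u(t\theta)$. Then
\[
\|\D^mu\|^2_{L^2}\geq\kappa\fint Q(w_\theta),
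\]
with equality if $u$ is radial or if $n=1$.
\end{lemma}

\pf{Lemma \ref{lines}}
For $p>-1$ let $J_p(W):=\int_0^\infty s^{m+p}|W^{(m)}|^2ds$. By definition,
\begin{equation}\label{QJ}
\kappa\,Q(w)=\tfrac12n\om_n4^m\big(J_{\frac n2-1}(W_0)+J_{\frac n2}(W_1)\big).
\end{equation}
Expand $u(r\theta)=\sum_Yr^lY(\theta)W_Y(r^2)$, where $Y$ runs through a basis of spherical harmonics which is orthonormal for $\fint$, and $l$ is the degree of $Y$. Each $W_Y$ is smooth on $[0,\infty)$ and has compact support.

With $s=r^2$ and $p=l+\frac n2-1$, the Laplacian acts on $W_Y$ as $4(s\partial_s^2+(p+1)\partial_s)$. Testing on monomials shows that
\[
\big(s\partial_s^2+(p+1)\partial_s\big)^m=s^{-p}\,\partial_s^m\,s^{m+p}\,\partial_s^m .
\]
We integrate by parts $m$ times. The boundary terms vanish because $p>-1$, and we obtain
\begin{equation}\label{EJ}
\|\D^mu\|^2_{L^2}=\tfrac12n\om_n4^m\sum_YJ_{l+\frac n2-1}(W_Y).
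\end{equation}
For $w_\theta$ we have $W_i(s)=\sum Y(\theta)s^{(l-i)/2}W_Y(s)$, the sum being over $l\equiv i \pmod 2$. By Parseval's identity,
\[
\fint J_{i+\frac n2-1}(W_i)=\sum_{l\equiv i}J_{i+\frac n2-1}\big(s^{(l-i)/2}W_Y\big).
\]
Finally, $(sW)^{(m)}=sW^{(m)}+mW^{(m-1)}$. Squaring, and integrating the cross term by parts, we find
\[
J_p(sW)=J_{p+2}(W)-m(p+1)\int_0^\infty s^{m+p}|W^{(m-1)}|^2ds\leq J_{p+2}(W).
\]
We apply this $(l-i)/2$ times and compare \eqref{QJ} with \eqref{EJ}. Nothing is lost if only $l=0,1$ occur. \qed
\medskip

From now on $n\geq2$, and hence $m\geq2$. For $0<a\leq b<\infty$ we set
\[
H:=\frac{2ab}{a+b},\qquad\e:=\frac{b-a}{b+a},\qquad V_0:=\frac{a^n+b^n}2 .
\]
Then $H=(1+\e)a\leq2a$ and $H\leq\sqrt{ab}\leq V_0^{1/n}$. We call $w\in C_c^\infty(\R)$ \emph{clamped} if $w,w',\dots,w^{(m-1)}$ vanish at $-a$ and at $b$. It need not vanish outside $(-a,b)$.

\begin{lemma}\label{kernels}
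There exist $K^0,K^1\in L^2(\tilde\nu;\R^2)$, vanishing on $(b^2,\infty)$, such that:
\begin{enumerate}
\item[(i)] $w^{(j)}(0)=\int K^j\cdot f\,d\nu$ for $j=0,1$ and every clamped $w$;
\item[(ii)] $K^0=(1,0)$ and $K^1=(0,\tau^{-1/2})$ on $(0,a^2)$;
\item[(iii)] for every $\mu\in\R$, the number $N(\mu):=\int|K^0+\mu K^1|^2d\tilde\nu$ equals
\[
H^{2m-1}\bigg[\Big(1+(2m-1)\frac{\e\mu}H\Big)^2+\frac{2m-1}{2m-3}\,\frac{\mu^2}{H^2}\bigg].
\]
\end{enumerate}
\end{lemma}

\pf{Lemma \ref{kernels}}
By Lemma \ref{lines} with $n=1$, the map $w\mapsto\tilde f$ is an isometry from the scalar product $\tilde\kappa^{-1}\int v^{(m)}w^{(m)}$ into $L^2(\tilde\nu;\R^2)$. It extends to $H^m_0(-a,b)$, and the densities of functions in this space vanish on $(b^2,\infty)$.

Let $g_j\in H^m_0(-a,b)$ represent the functional $w\mapsto w^{(j)}(0)$, and let $K^j$ be the image of $g_j$. A clamped $w$ restricts to an element of $H^m_0(-a,b)$, and $g_j$ vanishes outside this interval. Therefore
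\[
w^{(j)}(0)=\tilde\kappa^{-1}\int_\R g_j^{(m)}w^{(m)}=\int K^j\cdot\tilde f\,d\tilde\nu ,
\]
which is (i) by \eqref{weights}. Comparing (i) with \eqref{rep}, for arbitrary $f\in C_c^\infty((0,a^2);\R^2)$, gives (ii).

The number $N(\mu)$ is the squared norm of the functional $w(0)+\mu w'(0)$ on $H^m_0(-a,b)$. Put $\beta:=\e/H$. The map $t=y/(1-\beta y)$ sends $(-H,H)$ onto $(-a,b)$. By Bol's identity \eqref{bol}, the substitution $v(y)=(1-\beta y)^{2m-1}w(t)$ is an isometry from $H^m_0(-a,b)$ onto $H^m_0(-H,H)$. It gives
\[
w(0)+\mu w'(0)=\big(1+(2m-1)\beta\mu\big)v(0)+\mu v'(0).
\]
On the symmetric interval $(-H,H)$ the kernels are completely determined by (ii). They are orthogonal in $L^2(\tilde\nu;\R^2)$, with squared norms $H^{2m-1}$ and $\frac{2m-1}{2m-3}H^{2m-3}$. This proves (iii). \qed
\medskip

We now pass from $\tilde\nu$ to $\nu$. We use (ii) on $(0,a^2)$, and the inequality $d\nu\leq\gamma a^{1-n}d\tilde\nu$ on $(a^2,b^2)$. This gives
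\begin{equation}\label{Xi}
\|K^0\|^2\leq\Xi(a,b):=a^{2\al}+\gamma a^{1-n}\big(H^{2m-1}-a^{2m-1}\big)\leq2^{n-1}H^{2\al}
\end{equation}
and, if $\al>1$,
\begin{equation}\label{Kmu}
\begin{split}
\|K^0+\mu K^1\|^2\leq{}&a^{2\al}\Big(1+\frac\al{\al-1}\frac{\mu^2}{a^2}\Big)\\
&+\gamma a^{1-n}\Big[N(\mu)-a^{2m-1}\Big(1+\frac{2m-1}{2m-3}\frac{\mu^2}{a^2}\Big)\Big].
\end{split}
\end{equation}

Suppose that $|\Om|=\om_n$. For $x\in\Om$, let $\rho(\theta)$ be the least $r>0$ with $x+r\theta\notin\Om$, and let $a(\theta)\leq b(\theta)$ be the two numbers $\rho(\pm\theta)$. Polar coordinates about $x$ show that
\begin{equation}\label{polar}
\fint V_0=\fint\rho^n\leq1,\qquad d(x):=\frac{|\B_1(x)\setminus\Om|}{\om_n}\leq\fint(1-\rho^n)_+ .
\end{equation}
In particular, $\rho$ is finite a.e. If $u\in C_c^\infty(\Om)$, then $t\mapsto u(x+t\theta)$ is clamped, after a reflection if necessary. Reflection does not change $Q$. Thus Lemmas \ref{lines} and \ref{kernels} and the Cauchy-Schwarz inequality give the following.

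\begin{corollary}\label{pointwise}
If $u\in C_c^\infty(\Om)$ and $x\in\Om$, then $\|\D^mu\|^2_{L^2}\geq\kappa\,u(x)^2\fint\Xi(a,b)^{-1}$.
\end{corollary}

\pf{Theorem \ref{theorem1}}
By scaling, let $R=1$. A radial function $u(x)=w(|x|)$, where $w$ has density $(f_0,0)$ with $f_0\in C_c^\infty(0,1)$, satisfies $u(0)=\int f_0\,d\nu$ and $\|\D^mu\|_{L^2}^2=\kappa\int f_0^2\,d\nu$. Letting $f_0\to1$ in $L^2((0,1),\nu)$, we get $\La_\infty^m(\B_1)^2\leq\kappa$. It remains to bound $\La^m_\infty(\Om)$ from below.

\head{The case $m\geq n$.}
We claim that $\Xi(a,b)\leq V_0^{2\al/n}$, with equality only for $a=b$. By homogeneity we may take $a=1$. Both sides equal $1$ at $b=1$, and for $b>1$
\[
\frac{\partial\,\Xi}{\partial b}=\frac{4\al\,H^{2m-2n}H^{2n-2}}{(1+b)^2}<\al\,V_0^{\frac{2m-2n}n}\,b^{n-1}=\frac{\partial}{\partial b}V_0^{2\al/n}.
\]
This proves the claim. By convexity, the continuous function
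\[
\Theta(a,b):=\Xi(a,b)^{-1}-1+\tfrac{2\al}n(V_0-1)
\]
is therefore positive except at $(1,1)$. It tends to infinity as $a\to0$ or $b\to\infty$. Corollary \ref{pointwise} and \eqref{polar} give
\[
\|\D^mu\|_{L^2}^2\geq\kappa\,u(x)^2\Big(1+\fint\Theta\Big),
\]
whence $\La^m_\infty(\Om)^2\geq\kappa$. In the case of equality, $\fint\Theta\to0$ at the maximum points $x_j$ of $|u_j|$, for a minimising sequence $(u_j)$. Then $\rho\to1$ in measure, so $d(x_j)\to0$ and $\mA(\Om)=0$.

\head{The case $n/2<m<n$.}
Let $Y_1,\dots,Y_\ell$ be a basis of the homogeneous harmonic polynomials of degree $m$, orthonormal for $\fint$, and define
\[
Pu(x):=\frac1\ell\sum_jY_j\Big(\frac x{|x|}\Big)\,Y_j(\D)u(x).
\]
Since $\sum_jY_j(x)^2=\ell|x|^{2m}$, the Cauchy-Schwarz inequality and Plancherel's theorem give $\|Pu\|_{L^2}\leq\|\D^mu\|_{L^2}$.

Let $W(|x|^2)$ be the spherical mean of $u$. The operator $P$ commutes with rotations, so by Hobson's formula \eqref{hobson} the spherical mean of $Pu$ is $2^m|x|^mW^{(m)}(|x|^2)$. Taylor's formula for $W$ becomes
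\[
u(0)=\frac{(-1)^m}{2^{m-1}(m-1)!\,n\om_n}\int_\Om|x|^{m-n}Pu\,dx .
\]
We may translate any point to the origin. As $\int_{\B_1}|y|^{2m-2n}dy=n\om_n/(2m-n)$, it follows that
\[
\kappa\,u(x)^2\leq\|\D^mu\|_{L^2}^2\,\frac{\int_\Om|y-x|^{2m-2n}dy}{\int_{\B_1}|y|^{2m-2n}dy}.
\]
The weight is strictly decreasing in $|y-x|$. Hence the last quotient is at most $1$, and it can approach $1$ only if $d(x)\to0$. This completes the proof. \qed

\section{Eigenpairs in the case of the ball and the Faber-Krahn inequality for large orders}

Here we prove Theorem \ref{theorem2}. The letters $C,c$ denote positive constants which depend only on $n$, as do the constants implicit in $O(\cdot)$. The order $m$ is always assumed to be large in terms of $n$; in particular $\al\geq\max\{m/2,3\}$. For functions on $\R$ we write
\[
(v,w):=\frac n2\int_\R vw\,|t|^{n-1}dt .
\]

\head{The radial eigenpair.}
Let $d\sigma:=\frac n2s^{\frac n2-1}ds$, and define $\mT:L^2((0,1),\nu)\to L^2((0,1),\sigma)$ by
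\[
\mT\phi(s):=\int_0^1\Big(1-\frac s\tau\Big)_+^{m-1}\phi(\tau)\,d\nu(\tau).
\]
Put $\la:=\|\mT\|^{-2}$. Testing \eqref{1.1} with the radial functions $\mT\phi(|x|^2)$, $\phi\in C_c^\infty(0,1)$, we obtain from Lemma \ref{lines} that
\begin{equation}\label{ball}
\La^m_2(\B_1)^2\leq\kappa\la/\om_n .
\end{equation}
The operator $\mT$ is compact and has a non-negative kernel. It therefore attains its norm at some $h\geq0$, which we normalise by $\int_0^1h\,d\nu=1$. Then $h=\la\mT^*\mT h$. We set $U(t):=\mT h(t^2)$ for $|t|\leq1$, and $U:=0$ elsewhere. Thus $U(0)=1$ and
\begin{equation}\label{EL}
h(\tau)=\la\Big(\Big(1-\frac{t^2}\tau\Big)_+^{m-1},U\Big)\ \text{ for }0<\tau\leq1,\qquad\int_0^1h^2d\nu=\la(U,U).
\end{equation}

\begin{lemma}\label{radial}
Let $h_1:=h(1)$. Then
\[
\la\leq Cm^{n/2},\qquad|h(\tau)-h_1|\leq C|\log\tau|,\qquad|h_1-1|\leq C/m .
\]
\end{lemma}

\pf{Lemma \ref{radial}}
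For $s\leq1/m$ we have $\mT1(s)\geq\nu((\frac12,1))(1-2s)^{m-1}\geq c$, and this gives the first bound. Next, $0\leq U\leq(1-t^2)_+^{m-1}$, so $\la(1,U)\leq C$. We differentiate \eqref{EL} and use $(m-1)y(1-y)^{m-2}\leq1$ on $[0,1]$, to get $0\leq\tau h'(\tau)\leq C$. This is the second bound. The third follows on integrating the second, since $\int_0^1|\log\tau|\,d\nu=1/\al$. \qed

\head{Concentration of competitors.}
Let $|\Om|=\om_n$. For $u\in C_c^\infty(\Om)$ we write
\[
\mE:=\frac1\kappa\|\D^mu\|_{L^2}^2,\qquad\mM:=\frac1{\om_n}\int_\Om u^2 .
\]

\begin{lemma}\label{conc}
There are $C_0,c_0>0$, depending only on $n$, such that the following holds. If $u(0)=\|u\|_{L^\infty}=1$ and $\mE\leq2\la\mM$, then $\la\mM\leq C_0$ and
\begin{equation}\label{env}
u(x)^2\leq C_0\exp\big(-c_0m\min\{|x|^2,1\}\big),\qquad x\in\R^n.
\end{equation}
\end{lemma}

\pf{Lemma \ref{conc}}
Fix $x\in\Om$. Corollary \ref{pointwise}, the bounds \eqref{Xi} and $H\leq\sqrt{ab}$, and Jensen's inequality give
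\[
u(x)^2\leq2^{n-1}\mE\exp\Big(2\al\fint\log\rho\Big).
\]
Since $y-1-\log y\geq\frac12(1-y)_+^2$ for $y>0$, we deduce from \eqref{polar} that
\[
-n\fint\log\rho\geq\fint\big(\rho^n-1-\log\rho^n\big)\geq\frac12d(x)^2 .
\]
Let $x_0$ minimise $d(x)=|\B_1(x)\setminus\Om|/\om_n$ over $\R^n$. As $|\Om|=\om_n$,
\[
2d(x)\geq d(x)+d(x_0)\geq\frac{|\B_1(x)\setminus\B_1(x_0)|}{\om_n}\geq c\min\{|x-x_0|,1\}.
\]
Consequently,
\begin{equation}\label{env0}
u(x)^2\leq C\mE\exp\big(-cm\min\{|x-x_0|^2,1\}\big).
\end{equation}
We integrate the minimum of this bound and $1$ over $\Om$. By Lemma \ref{radial},
\[
\mE\leq2\la\mM\leq C\big(\log(2+\mE)\big)^{n/2}+Cm^{n/2}e^{-cm}\mE .
\]
For large $m$ this implies $\mE\leq C$ and $\la\mM\leq C$. Taking $x=0$ in \eqref{env0} then gives $|x_0|^2\leq C/m$, and \eqref{env} follows from \eqref{env0}. \qed

\head{The inequality on a single line.}
The next result is the core of the proof. The number
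\[
L:=\frac{2\al}n\,h_1^2
\]
plays the role of a Lagrange multiplier for the volume constraint.

\begin{proposition}\label{oneline}
Let $J\subseteq\R$ be open with $V:=\frac n2\int_J|t|^{n-1}dt<\infty$, and suppose that $(-a,b)$ is a component of $J$, where $0<a\leq b$. Let $w\in C_c^\infty(J)$ satisfy
\[
w(0)=1,\qquad w'(0)=0,\qquad w(t)^2\leq C_0\exp\big(-c_0m\min\{t^2,1\}\big).
\]
Then, for $m\geq m_0(n)$,
\[
Q(w)-\la(w,w)+L(V-1)\geq c\,(1-a)_+^2 .
\]
\end{proposition}

\pf{Proposition \ref{oneline}}
Put $\underline a:=\min\{a,1\}$ and $\bar b:=\max\{b,1\}$. We measure the distance of $(-a,b)$ from $(-1,1)$ by
\[
X:=\frac{2\al}n(V_0-1),\qquad Y:=\e\sqrt{(2m-1)(2m-3)},\qquad\xi:=|X|+Y .
\]
Note that $H^{2\al}\leq V_0^{2\al/n}\leq e^X$.

Let $\mathcal N(v)$ be the part of the integral $(v,v)$ over $|t|\leq\bar b$. The remaining part of $\la(w,w)$ is at most $C_0\la e^{-c_0m}(V-V_0)$, and hence at most $L(V-V_0)$. It is therefore enough to prove that
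\begin{equation}\label{goal}
\mathcal D:=Q(w)-\la\mathcal N(w)+h_1^2X\geq c\,(1-a)_+^2 .
\end{equation}
We apply Lemma \ref{kernels} with the value of $\mu$ which minimises $N(\mu)$:
\[
\mu:=-\frac{(2m-3)\e H}{1+Y^2},\qquad N(\mu)=\frac{H^{2m-1}}{1+Y^2},\qquad K:=K^0+\mu K^1 .
\]
Then $|\mu|\leq HY$. If $f$ is the density of $w$, the conditions at the origin give $\langle f,K\rangle=1$.

\smallskip
\emph{Step 1: large $\xi$.}
By \eqref{Kmu}, $\|K\|^2\leq2a^{1-n}N(\mu)\leq2^ne^X/(1+Y^2)$. The pointwise bound on $w$ and Lemma \ref{radial} give
\[
\la\mathcal N(w)\leq C+Cm^{n/2}e^{-c_0m}\,\bar b^{\,n}\leq C+\tfrac14|X| .
\]
Since $Q(w)\geq\|K\|^{-2}$ and $|h_1^2-1|\leq\frac14$, we obtain
\[
\mathcal D\geq2^{-n}e^{-X}(1+Y^2)+X-\tfrac12|X|-C .
\]
The right hand side does not involve $m$ and tends to infinity with $\xi$. So there is $M=M(n)$ such that $\mathcal D\geq1$ whenever $\xi\geq M$.

From now on we assume $\xi\leq M$. Writing $\Sigma:=(\underline a^2,\bar b^2)$, we then have
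\begin{equation}\label{near}
|a-1|+|b-1|\leq C\xi/m,\qquad\nu(\Sigma)\leq C\xi,\qquad|\mu|\leq C\xi .
\end{equation}

\smallskip
\emph{Step 2: the norm of $K$.}
Define $Z$ by $e^Z=N(\mu)/a^{2m-1}=(1+\e)^{2m-1}/(1+Y^2)$, so that $|Z|\leq C\xi$. In \eqref{Kmu}, the two terms containing $\mu^2$ explicitly cancel up to $O(\xi^2/m)$. Since $\gamma=1+O(1/m)$, we also have
\[
1+\gamma(e^Z-1)=e^{\gamma Z}+O(\xi^2/m),\qquad a^{2\al}e^{\gamma Z}=\frac{H^{2\al}}{(1+Y^2)^\gamma}=\frac{H^{2\al}}{1+Y^2}+O(\xi^2/m).
\]
Together with Lemma \ref{kernels}(ii), this yields
\begin{equation}\label{fine}
a^{2\al}\leq\|K\|^2\leq\frac{e^X}{1+Y^2}+\frac{C\xi^2}m .
\end{equation}
In particular, $\|K\|^{2}=1+O(\xi)$ and $\|K\|^{-2}=1+O(\xi)$. Moreover $\int_\Sigma|K|^2d\nu\leq\|K\|^2-\underline a^{2\al}\leq C\xi$. By \eqref{near} and the Cauchy-Schwarz inequality,
\begin{equation}\label{KSigma}
\int_\Sigma|K|\,d\nu\leq C\xi .
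\end{equation}

\smallskip
\emph{Step 3: an identity for $\mathcal D$.}
Let $k:=((h-h_1)\chi_{(0,1)},0)$ and $z:=w-U$. With $\pi_\tau$ as in \eqref{rep}, consider the polynomials
\begin{equation}\label{Pi}
\Pi_r(t):=\int_{r^2}^\infty\pi_\tau(t)\,d\nu(\tau).
\end{equation}
For $|t|\leq1$, formula \eqref{rep} expresses $w(t)$ as the sum of $\mT f_0(t^2)$, an odd function, and $\Pi_1(t)$. Therefore, by \eqref{EL},
\[
\la(w,U)=\int_0^1f_0h\,d\nu+\la(\Pi_1,U),\qquad1=w(0)=\int_0^1f_0\,d\nu+\Pi_1(0).
\]
It follows that
\[
\la(w,U)=\langle f,k\rangle+h_1+\mathcal B,\qquad\text{where }\ \mathcal B:=\la(\Pi_1,U)-h_1\Pi_1(0).
\]
Further, $\mathcal N(w)=2(w,U)-(U,U)+\mathcal N(z)$ and $\la(U,U)=\|k\|^2+2h_1-h_1^2$. Substituting into \eqref{goal}, we find
\begin{equation}\label{identity}
\mathcal D=\|f-k\|^2+h_1^2(X-1)-2\mathcal B-\la\mathcal N(z).
\end{equation}

Now $\langle f-k,K\rangle=h_1-\eta$, where $\eta:=\int_0^1(h-h_1)(K_0-1)\,d\nu$ and $K_0$ is the first component of $K$. The integrand vanishes outside $\Sigma$, while $|k|\leq C\xi/m$ on $\Sigma$ by Lemma \ref{radial}. Hence \eqref{near} and \eqref{KSigma} give $|\eta|\leq C\xi^2/m$. We decompose
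\begin{equation}\label{split}
f=k+\frac{h_1-\eta}{\|K\|^2}\,K+g,\qquad\langle g,K\rangle=0,\qquad\delta:=\|g\| .
\end{equation}
By \eqref{fine}, and because $|X|\leq M$,
\begin{equation}\label{gain}
\begin{split}
\|f-k\|^2+h_1^2(X-1)&\geq h_1^2\big(e^{-X}-1+X+e^{-X}Y^2\big)+\delta^2-C\xi^2/m\\
&\geq c\,\xi^2+\delta^2 .
\end{split}
\end{equation}

\smallskip
\emph{Step 4: the error terms.}
The coefficient of $K$ in \eqref{split} is $h_1+O(\xi)$. Let $\phi:=f-(h\chi_{(0,1)},0)$. Lemma \ref{kernels}(ii), \eqref{near} and \eqref{KSigma} then show that
\begin{equation}\label{phi}
\Big(\int_0^{\underline a^2}|\phi|^2d\nu\Big)^{1/2}+\int_\Sigma\big(|f|+|\phi|\big)\,d\nu\leq C(\xi+\delta).
\end{equation}
We use Lemma \ref{hermite} of the first Appendix, in which now $\ell\leq C\xi$ and $F\leq C(\xi+\delta)$.

By \eqref{EL}, the expression defining $\mathcal B$ vanishes if $\Pi_1$ is replaced by $(1-t^2)^{m-1}$. It also vanishes on odd functions. Since $0\leq U\leq1$, Lemma \ref{hermite}(a) gives
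\begin{equation}\label{Bsmall}
|\mathcal B|\leq C\xi(\xi+\delta)\,\la\int_\R|t|^ne^{-cmt^2}dt\leq Cm^{-1/2}(\xi+\delta)^2 .
\end{equation}

Next, for $|t|\leq\bar b$ we have
\begin{equation}\label{zrep}
z(t)=\Pi_{\bar b}(t)+\int_0^{\bar b^2}\Big(1-\frac{t^2}\tau\Big)_+^{m-1}\Big(\phi_0+\frac t{\sqrt\tau}\phi_1\Big)d\nu .
\end{equation}
Put $E(t):=(1-t^2/\bar b^2)^{m-1}$. For $\tau\leq\bar b^2$ and $|t|\leq\bar b$, the mean value theorem gives
\[
0\leq E(t)-\Big(1-\frac{t^2}\tau\Big)_+^{m-1}\leq C\,\frac{m(\bar b^2-\tau)}\tau\,t^2e^{-cmt^2}.
\]
The weight $(1+m(\bar b^2-\tau))/\tau$ is bounded by $C$ on $\Sigma$, and its norm in $L^2((0,1),\nu)$ is at most $C$. By \eqref{phi}, its integral against $|\phi|\,d\nu$ over $(0,\bar b^2)$ is at most $C(\xi+\delta)$. Recall that $z(0)=0$. From \eqref{zrep} and Lemma \ref{hermite}(b) we conclude that
\[
|z(t)|=|z(t)-E(t)z(0)|\leq C(\xi+\delta)\,|t|\,e^{-cmt^2},\qquad|t|\leq\bar b .
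\]
Therefore
\begin{equation}\label{zsmall}
\la\mathcal N(z)\leq Cm^{-1}(\xi+\delta)^2 .
\end{equation}
Inserting \eqref{gain}, \eqref{Bsmall} and \eqref{zsmall} into \eqref{identity}, we obtain $\mathcal D\geq c\,\xi^2$ for large $m$. In view of \eqref{near}, this proves \eqref{goal}. \qed

\pf{Theorem \ref{theorem2}}
By scaling, let $|\Om|=\om_n$. Because of \eqref{ball}, it suffices to prove that
\begin{equation}\label{final}
\mE\geq\big(1+c\,\mA(\Om)^2\big)\la\mM\qquad\text{for all }u\in C_c^\infty(\Om)\setminus\{0\}.
\end{equation}
As $\mA(\Om)\leq1$, we may assume $\mE\leq2\la\mM$. After a translation and multiplication by a constant, $u(0)=\|u\|_{L^\infty}=1$. Then $\D u(0)=0$, and Lemma \ref{conc} applies.

For a.e.\ $\theta$, the function $w_\theta(t)=u(t\theta)$ and the set $J=\{t:t\theta\in\Om\}$ satisfy the hypotheses of Proposition \ref{oneline}, after a reflection if necessary. In polar coordinates, $\fint(w_\theta,w_\theta)=\mM$ and $\fint V=1$. We average over $\theta$, and use Lemma \ref{lines}, Jensen's inequality and \eqref{polar}:
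\[
\mE-\la\mM\geq c\fint(1-a)_+^2\geq c\,d(0)^2\geq c\,\mA(\Om)^2 .
\]
Since $\la\mM\leq C_0$, this gives \eqref{final}. \qed

\begin{remark}[Optimality of the exponent]\label{sharp}
Let $A$ be the diagonal matrix with entries $e^t,e^{-t},1,\dots,1$, and let $u$ be radial. By Plancherel's theorem,
\[
\|\D^m(u\circ A)\|_{L^2}^2=\|\D^mu\|_{L^2}^2\fint|A\theta|^{2m},
\]
and for fixed $m$ the last factor is $1+O(t^2)$. By \eqref{final}, equality holds in \eqref{ball}, so radial functions suffice on the ball. Hence the ellipsoid $A^{-1}\B_1$ has a deficit $O(t^2)$, whereas its asymmetry is comparable to $|t|$.
\end{remark}

\section{Appendix: Uniform estimates for two-point Hermite interpolation}

This appendix proves the bounds on the polynomials \eqref{Pi} which were used in Step 4. What matters is that the constants do not depend on the degree.

\begin{lemma}\label{hermite}
Let $\ell_0>0$, and let $m$ be large in terms of $\ell_0$ and $n$. Suppose that $0<a\leq b$ and $\ell:=m(|a-1|+|b-1|)\leq\ell_0$. Let $w$ be clamped, with density $f$, and put
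\[
\underline a:=\min\{a,1\},\qquad\bar b:=\max\{b,1\},\qquad F:=\int_{\underline a^2}^{\bar b^2}|f|\,d\nu .
\]
Then there are $C,c>0$, depending only on $\ell_0$, and $c_1\in\R$, such that for real $t$:
\begin{enumerate}
\item[(a)] $\big|\Pi_1(t)-(1-t^2)^{m-1}(\Pi_1(0)+c_1t)\big|\leq C\ell F\,|t|\,e^{-cmt^2}$ if $|t|\leq1$;
\item[(b)] $\big|\Pi_{\bar b}(t)-(1-t^2/\bar b^2)^{m-1}\Pi_{\bar b}(0)\big|\leq CF\,|t|\,e^{-cmt^2}$ if $|t|\leq\bar b$.
\end{enumerate}
\end{lemma}

\pf{Lemma \ref{hermite}}
Each $\Pi_r$ has degree at most $2m-1$. By \eqref{rep}, the difference $w(t)-\Pi_r(t)=\int_{t^2}^{r^2}\pi_\tau(t)\,d\nu$ vanishes to order $m$ at $t=\pm r$. So $\Pi_a$ vanishes to order $m$ at $-a$, and $\Pi_b$ vanishes to order $m$ at $b$.

Let $q(t):=(b-t)^m(t+a)^m$, and let $\Gamma$ be the circle $|\zeta-1|=\frac1{20}$. Then $\Pi_a/q$ is holomorphic outside $\Gamma$ and vanishes at infinity, while $\Pi_b/q$ is holomorphic inside $\Gamma$. Since $\Pi_a-\Pi_b=\int_{a^2}^{b^2}\pi_\tau\,d\nu$, Cauchy's formula gives, for $t$ outside $\Gamma$,
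\begin{equation}\label{cauchy}
\Pi_a(t)=\frac{q(t)}{2\pi i}\oint_\Gamma\int_{a^2}^{b^2}\frac{\pi_\tau(\zeta)}{q(\zeta)\,(t-\zeta)}\,d\nu(\tau)\,d\zeta .
\end{equation}

On the set $\{|\zeta|\leq2,\ |1-\zeta^2|\geq\frac1{20}\}$, which contains $\Gamma$, the ratios $(b-\zeta)(\zeta+a)/(1-\zeta^2)$ and $(1-\zeta^2/\tau)/(1-\zeta^2)$ are $1+O(\ell/m)$ for $\tau\in[\underline a^2,\bar b^2]$. Hence on this set
\begin{equation}\label{approx}
\begin{split}
q(\zeta)^{\pm1}&=(1-\zeta^2)^{\pm m}\big(1+O(\ell)\big),\\
\pi_\tau(\zeta)&=(1-\zeta^2)^{m-1}\big(f_0(\tau)+\zeta f_1(\tau)+O(\ell)|f(\tau)|\big).
\end{split}
\end{equation}
If $|t|\leq2$ and $|1-t^2|\geq\frac14$, then $t$ lies outside $\Gamma$ at a distance of at least $\frac1{30}$, and
\[
\frac1{2\pi i}\oint_\Gamma\frac{f_0+\zeta f_1}{(1-\zeta^2)(t-\zeta)}\,d\zeta=\frac{(f_0+f_1)(1+t)}{2(1-t^2)}.
\]
We insert \eqref{approx} into \eqref{cauchy} and into $\Pi_r=\Pi_a+\int_{r^2}^{a^2}\pi_\tau\,d\nu$. For each $r\in[\underline a,\bar b]$, this gives
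\begin{equation}\label{form}
\Pi_r(t)=(1-t^2)^{m-1}(c_2+c_1t)+\Psi(t),\qquad|c_1|+|c_2|\leq CF,
\end{equation}
with real $c_1,c_2$ and a polynomial $\Psi$ such that
\[
|\Psi(t)|\leq C\ell F\max\big\{|1-t^2|,\tfrac14\big\}^{m-1}\qquad\text{for complex }|t|\leq2 .
\]
On the region $|1-t^2|\leq\frac14$, the last bound follows from the maximum principle.

Finally, let $S$ be any polynomial with $|S(t)|\leq A\max\{|1-t^2|,\frac14\}^{m-1}$ for $|t|\leq2$, and let $r\in\{1,\bar b\}$. We claim that
\begin{equation}\label{schwarz}
\big|S(t)-(1-t^2/r^2)^{m-1}S(0)\big|\leq CA\,|t|\,e^{-cmt^2},\qquad t\in[-r,r].
\end{equation}
Indeed, $S(t)/(1-t^2/r^2)^{m-1}$ is holomorphic and bounded by $CA$ on the disc $|t|\leq\frac34$. So the Schwarz lemma gives \eqref{schwarz} for $|t|\leq\frac12$. For $\frac12\leq|t|\leq r$, both terms on the left are at most $CA(4/5)^m$.

Taking $r=1$ and $S=\Psi$ in \eqref{form} and \eqref{schwarz} proves (a). Taking $r=\bar b$ and $S=\Pi_{\bar b}$ proves (b). \qed

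\section{Appendix: Some useful results}\label{useful}

Three classical facts have been used above. We state them in the form needed.

\head{Even functions.}
By a theorem of Whitney \cite{W}, an even function in $C^\infty(\R)$ has the form $W(t^2)$ with $W\in C^\infty([0,\infty))$. Consequently, a smooth function of parity $(-1)^l$ which is $O(|t|^l)$ at the origin has the form $t^lW(t^2)$. This applies to $t\mapsto\fint u(t\theta)Y(\theta)$, when $u$ is smooth and $Y$ is a spherical harmonic of degree $l$.

\head{Bol's identity.}
Let $t=y/(1-\beta y)$ and $v(y)=(1-\beta y)^{2m-1}w(t)$. Then, by \cite{Bol},
\begin{equation}\label{bol}
v^{(2m)}(y)=(1-\beta y)^{-2m-1}\,w^{(2m)}(t).
\end{equation}
Since $dt=(1-\beta y)^{-2}dy$, integration by parts gives $\int|v^{(m)}|^2dy=\int|w^{(m)}|^2dt$ whenever $v$ has compact support in $\{\beta y<1\}$.

\head{Hobson's formula.}
If $Y$ is a homogeneous harmonic polynomial of degree $m$ on $\R^n$ and $W$ is smooth, then, by \cite{Ho},
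\begin{equation}\label{hobson}
Y(\D)\big[W(|x|^2)\big]=2^m\,Y(x)\,W^{(m)}(|x|^2).
\end{equation}

\end{document}
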